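\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{notation}{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\dl}{dl}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\GL}{GL}
\let\leq\leqslant
\let\geq\geqslant

\begin{document}

\title[Derived length and class sizes]{On the derived length of a finite soluble group with few conjugacy class sizes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a finite soluble group with $s$ different conjugacy class sizes has derived length at most $2s+11\log_2s+20$. This answers in the affirmative the question whether the derived length is bounded in terms of the number of class sizes. The same bound holds for a soluble normal subgroup $N$ of an arbitrary finite group $G$ if, for each prime $p$, the sizes of the $G$-classes in $N$ have at most $s$ different $p$-parts.
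\end{abstract}

\maketitle

\section{Introduction}

The degrees of the irreducible characters of a finite group $G$ and the sizes of its conjugacy classes often restrict the structure of $G$ in similar ways. For characters, the number of different degrees controls the derived length $\dl(G)$. By Taketa's argument \cite{tak}, a monomial group with $n$ degrees, in particular a nilpotent one, has derived length at most $n$. Isaacs \cite{isa75} obtained a bound linear in $n$ for all soluble groups.

The corresponding problem for classes asks whether the derived length of a soluble group is bounded in terms of the number of its class sizes; see Keller's paper \cite{kel06}, and the survey \cite{cam} for the background. It\^o \cite{ito} proved that a group with two class sizes is nilpotent, and Ishikawa \cite{ish} showed that its nilpotency class is at most $3$. Mann \cite{man} and Isaacs \cite{isa08} extended Ishikawa's theorem to the subgroup generated by the smallest non-central classes of a nilpotent group; for recent work on this subgroup see \cite{zg}. With three class sizes the nilpotency class is no longer bounded, as dihedral $2$-groups show.

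The strongest general result is due to Keller \cite{kel06}. He proved that for a soluble group $G$ with Fitting subgroup $F(G)$, the derived length of $G/F(G)$ is bounded by a logarithmic function of the number of class sizes. The difficulty therefore lies in $F(G)$, where no substitute for Taketa's argument was available. To our knowledge, no bound for the derived length was known even for $p$-groups with three class sizes.

We solve the problem in a more general form. Throughout, groups are finite, logarithms are to base $2$, and $m_p$ is the largest power of a prime $p$ dividing an integer~$m$.

\begin{theorem}\label{t-main}
Let $N$ be a soluble normal subgroup of a group $G$, and let $s\geq2$ be an integer. Suppose that for every prime $p$ the numbers $|x^G|_p$, $x\in N$, take at most $s$ values. Then
$$
\dl(F(N))\leq 2s-2\qquad\text{and}\qquad \dl(N/F(N))\leq 11\log s+22.
$$
\end{theorem}

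The group $G$ itself need not be soluble, and the classification of finite simple groups is not used.

\begin{corollary}\label{c-main}
If a group has $s$ conjugacy class sizes, then its soluble radical has derived length at most $2s+11\log s+20$. A non-abelian nilpotent group with $s$ class sizes has derived length at most $2s-2$.
\end{corollary}

The plan of the proof for $F(N)$ loosely resembles Khukhro's solution \cite{khu} of Hartley's problem on small centralizers. He measures the centralizer of an automorphism by the set of commutators with it, and follows the order of this centralizer along a normal series. The order is monotone, and a stretch on which it stays constant has bounded Fitting height. The height of the whole group is thus controlled by the number of values that the order can take.

In our problem there is no distinguished element, and the hypothesis does not obviously pass to quotients. We therefore keep the group fixed and let the element move down the series, replacing it each time by a member of its own commutator set. The centralizer then grows by a counting argument which adapts a lemma of Isaacs \cite{isa08}. The main new point is the construction of a series along which this step can be repeated, at a cost of at most $2$ in derived length each time.

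For $N/F(N)$ we need a result on orbits of linear groups. When $G$ is soluble and irreducible and $N=G$, logarithmic bounds in terms of the number of orbit sizes, or of their $p'$-parts, were obtained by Keller \cite{kel02,kel06}. We give an independent proof that applies to any $G$ and uses one prime at a time.

\begin{theorem}\label{t-lin}
Let $V$ be a finite vector space over $\mathbb F_p$, let $G\leq\GL(V)$, and let $N$ be a soluble normal subgroup of $G$ with $O_p(N)=1$. Suppose that for every prime $r\ne p$ the numbers $|v^G|_r$, $0\ne v\in V$, take at most $s$ values, where $s\geq2$. Then $\dl(N)\leq 11\log s+22$.
\end{theorem}

This theorem also has a consequence for characters. Let $\cd(G|N)$ be the set of degrees of the irreducible characters of $G$ whose kernels do not contain $N$. For soluble $N$, Isaacs and Knutson \cite{ik} bounded $\dl(N)$ by a quadratic function of $|\cd(G|N)|$, and by a linear one if $G$ is soluble. We obtain a linear bound for every $G$.

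\begin{corollary}\label{c-char}
If $N$ is a soluble normal subgroup of a group $G$ and $n=|\cd(G|N)|$, then $\dl(N)\leq n+11\log(n+1)+22$.
\end{corollary}

\section{Preliminaries}

Groups act on the right, and $[x,a]=x^{-1}x^a$. The terms of the derived and lower central series of $G$ are denoted by $G^{(i)}$ and $\gamma_i(G)$. A group of automorphisms of an abelian group that acts trivially on the factors of a series of length $m$ has nilpotency class less than $m$, and hence derived length at most $\lceil\log m\rceil$.

\begin{notation}
For an element $x$ and a subgroup $A$ of a group $G$, we put $I_A(x)=\{[x,a]\mid a\in A\}$.
\end{notation}

Part (a) of the first lemma is the count used in \cite[Lemma~2.1]{khu}. Part (b) is modelled on the lemma in \cite{isa08}, in which $A$ is an abelian normal subgroup and whole class sizes are compared. Part (c) is standard.

\begin{lemma}\label{l-com}
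Let $x$ be an element and $A$ a subgroup of a group $G$.
\begin{itemize}
\item[\rm(a)] We have $|I_A(x)|=|A:C_A(x)|$.
\item[\rm(b)] If $A$ is a $p$-group which is normalized by $C_G(x)$ and centralizes $I_A(x)$, then $|y^G|_p<|x^G|_p$ for every non-trivial $y\in I_A(x)$.
\item[\rm(c)] If $K$ is a normal $r'$-subgroup of $G$ for a prime $r$, then there is $y\in xK$ such that $|y^G|_r=|(xK)^{G/K}|_r$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The set $xI_A(x)$ is the orbit of $x$ under conjugation by $A$.

(b) Put $I=I_A(x)$, and let $S$ be a Sylow $p$-subgroup of $C_G(x)$. Then $SA$ is a $p$-group. Since $S\cap A\leq C_A(x)$, part (a) gives $|SA|\geq|S|\,|I|$. Both $S$ and $A$ leave $I\setminus\{1\}$ invariant, so
$$
|C_{SA}(y)|\geq\frac{|S|\,|I|}{|I|-1}>|S|.
$$
Hence $|C_G(y)|_p>|C_G(x)|_p$.

(c) Let $T$ be the inverse image of $C_{G/K}(xK)$. A Sylow $r$-subgroup of $T$ acts by conjugation on the coset $xK$, whose size is prime to $r$. It therefore fixes some $y\in xK$. As $C_G(y)\leq T$, we get $|G:C_G(y)|_r=|G:T|_r$.
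\end{proof}

We record two more elementary facts.

\begin{lemma}\label{l-set}
Let an $r$-group $S$ act on a finite set $\Delta$ with all orbits of length at most $t$, where $t\geq1$. For $0\leq b\leq|\Delta|$ there is a $b$-element subset of $\Delta$ whose stabilizer in $S$ has index at most $t$.
\end{lemma}

\begin{proof}
We use induction on $t$, and may assume that $0<b<|\Delta|$. The subset can be made up of whole orbits and a part of one more orbit, so we may also assume that $S$ is transitive. A maximal subgroup containing a point stabilizer is normal of index $r$, and its orbits have length at most $t/r$. The induction hypothesis for this subgroup gives the result.
\end{proof}

\begin{lemma}\label{l-fit}
Let $D$ be a normal subgroup of a soluble group $N$. If $D$ induces an $r$-group of automorphisms on $O_r(N)$ for every prime $r$, then $D\leq F(N)$.
\end{lemma}

\begin{proof}
Put $F=F(N)$. By hypothesis, $D/C_D(F)$ is nilpotent and $D\cap F$ lies in the hypercentre of $D$. Since $C_D(F)\leq D\cap F$, the group $D$ is nilpotent.
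\end{proof}

Let an abelian $p'$-group $A$ act on a finite vector space $V$ over $\mathbb F_p$. For $H\leq A$ we write $V_H$ for the sum of the irreducible $A$-submodules with kernel $H$. Then $V$ is the direct sum of the $V_H$, and $V_H\ne0$ only if $A/H$ is cyclic. Suppose that
\begin{equation}\label{e-sum}
v=u_1+\dots+u_k,\qquad 0\ne u_i\in V_{H_i},
\end{equation}
with distinct subgroups $H_i$. Then $C_A(v)=\bigcap H_i$, and any element of $\GL(V)$ that normalizes $A$ and fixes $v$ permutes the vectors $u_i$.

Three known theorems will be used. The first is Thompson's theorem on critical subgroups.

\begin{theorem}[{\cite[Theorem~5.3.11]{gor}}]\label{t-crit}
Every $r$-group $R$ has a characteristic subgroup $C$ such that $C/Z(C)$ is elementary abelian, $[R,C]\leq Z(C)=C_R(C)$, and every non-trivial $r'$-automorphism of $R$ acts non-trivially on $C$.
\end{theorem}

\begin{theorem}[{see \cite[\S3]{mw}}]\label{t-mw}
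A soluble completely reducible linear group of degree $n$ has derived length at most $2\log(2n)$.
\end{theorem}

The third is needed only for Corollary~\ref{c-char}.

\begin{theorem}[\cite{ik}]\label{t-ik}
If $N$ is a nilpotent normal subgroup of a group $G$, then $\dl(N)\leq|\cd(G|N)|$.
\end{theorem}

\section{Proofs of the main results}

We begin with the proposition that deals with the Fitting subgroup.

\begin{proposition}\label{p-nil}
Let $P$ be a normal $p$-subgroup of a group $G$. If the numbers $|x^G|_p$, $x\in P$, take at most $s$ values, where $s\geq2$, then $\dl(P)\leq2s-2$.
\end{proposition}

\begin{proof}
Starting with $U_0=1$, we define characteristic subgroups $Z_i$, $M_i$, $U_{i+1}$ of $P$ by
$$
Z_i/U_i=Z(P/U_i),\qquad M_i=C_P(Z_i),\qquad U_{i+1}/U_i=C_{P/U_i}(M_i).
$$
Thus
\begin{equation}\label{e-ser}
[Z_i,P]\leq U_i,\qquad [Z_i,M_i]=1,\qquad [U_{i+1},M_i]\leq U_i.
\end{equation}
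Since $Z_i\leq U_{i+1}$, the subgroups $U_i$ increase strictly until they reach $P$. Let $n$ be the least index with $U_n=P$.

\begin{lemma}\label{l-step}
For every $x\in Z_{i+1}\setminus U_{i+1}$ there is $y\in Z_i\setminus U_i$ such that $|y^G|_p<|x^G|_p$.
\end{lemma}

\begin{proof}
We have $[x,g]\in U_{i+1}$ for all $g\in P$, and $[x,a]\in U_{i+1}\cap M_i$ for all $a\in M_i$. By \eqref{e-ser}, the subgroups $U_{i+1}$ and $M_i$ commute modulo $U_i$. Hence for $a,b\in M_i$ and $g\in P$ the following congruences hold modulo $U_i$:
\begin{align*}
[x,ab]&=[x,b]\,[x,a]^b\equiv[x,a]\,[x,b],\\
[x,a]^g&=[x[x,g],a^g]=[x,a^g]^{[x,g]}\,[[x,g],a^g]\equiv[x,a^g].
\end{align*}
So the map $a\mapsto[x,a]U_i$ is a homomorphism of $M_i$ onto a normal subgroup of $P/U_i$. This normal subgroup is non-trivial because $x\notin U_{i+1}$. It therefore meets the centre $Z_i/U_i$ non-trivially.

It follows that
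$$
A=\{a\in M_i\mid [x,a]\in Z_i\}
$$
is a subgroup, and that $I_A(x)$ contains an element $y\in Z_i\setminus U_i$. The subgroup $A$ is normalized by $C_G(x)$, since $M_i$ and $Z_i$ are normal in $G$. It centralizes $I_A(x)$, since $[Z_i,M_i]=1$. Lemma~\ref{l-com}(b) now gives the required inequality.
\end{proof}

We return to the proposition, where we may assume that $n\geq2$. Starting from any element of $Z_{n-1}\setminus U_{n-1}$ and applying Lemma~\ref{l-step} repeatedly, we obtain $n$ different values of $|x^G|_p$. Hence $n\leq s$, and it remains to show that $\dl(P)\leq2n-2$.

We have $U_1=Z(P)$, so $Z_1$ is the second centre of $P$, and $P'\leq M_1$. If $n=2$, then $[P,P']\leq Z(P)$ by \eqref{e-ser}, and $P''\leq\gamma_4(P)=1$.

Let $n\geq3$. By \eqref{e-ser} we have $[Z_{i+1},M_i,M_i,M_i]=1$. The three subgroup lemma gives $\gamma_3(M_i)\leq M_{i+1}$, whence
$$
M_i''\leq\gamma_4(M_i)\leq[M_{i+1},P]\leq M_{i+1}.
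$$
By induction, $P^{(2i-1)}\leq M_i$ for all $i\geq1$. Since $P=U_n$, we obtain
$$
P^{(2n-3)}\leq M_{n-2}''\leq[M_{n-1},P]\leq U_{n-1}\cap M_{n-1}.
$$
The last subgroup is abelian, so $P^{(2n-2)}=1$.
\end{proof}

We now prepare for the proof of Theorem~\ref{t-lin}. In the next two lemmas, $V$ is a finite vector space over $\mathbb F_p$, $G\leq\GL(V)$, and $r\ne p$ is a prime such that the numbers $|v^G|_r$, $0\ne v\in V$, take at most $s$ values, where $s\geq2$. The stabilizer of a vector $v$ is denoted by $G_v$.

\begin{lemma}\label{l-rank}
Let $B$ be an elementary abelian $r$-subgroup of $G$. Then $B$ has rank less than $5s^2$ in each of the following cases:
\begin{itemize}
\item[\rm(a)] $B$ is normal in $G$;
\item[\rm(b)] $B$ is a maximal elementary abelian subgroup of a normal $r$-subgroup $E$ of $G$ such that $|E'|=r$ and $V$ is homogeneous as an $E'$-module.
\end{itemize}
\end{lemma}

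\begin{proof}
Let $t$ be the rank of $B$. As $B$ acts faithfully, it has subgroups $H_1,\dots,H_t$ of index $r$ with trivial intersection such that all $V_{H_i}$ are non-zero. Choose $0\ne u_i\in V_{H_i}$, and put $v_\Delta=\sum_{i\in\Delta}u_i$ for $\Delta\subseteq\{1,\dots,t\}$. Then $|B:C_B(v_\Delta)|=r^{|\Delta|}$. We claim that
\begin{equation}\label{e-norm}
G_{v_\Delta}\leq N_G(B)\qquad\text{whenever }|\Delta|\geq7.
\end{equation}

Only case (b) needs a proof. We use a form of the discrete uncertainty principle (compare \cite{ds}) to show that a vector cannot have few eigencomponents for two different conjugates of $B$. The subring of $\operatorname{End}(V)$ generated by $E'$ is a field $\mathbb K$ containing a primitive $r$th root of unity. The group $E$ acts $\mathbb K$-linearly, and $G$ acts semilinearly. The subgroup $B$ contains $E'$ and is diagonalizable over $\mathbb K$. All its eigencharacters restrict to the same faithful character of $E'$, so each is determined by its kernel. Thus the $u_i$ are eigenvectors for $B$, and their characters form a basis of the dual group of $B$.

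Put $v=v_\Delta$ and $k=|\Delta|\geq7$. Suppose that $B_1=B^g\ne B$ for some $g\in G_v$. Then $v$ has exactly $k$ non-zero eigencomponents for $B$, and also exactly $k$ for $B_1$. Put $B_0=B\cap B_1$ and $|B:B_0|=r^j$. Let $l$ be the number of non-zero eigencomponents of $v$ for $B_0$. The restrictions to $B_0$ of $k$ independent characters of $B$ span a space of dimension at least $k-j$. Hence
$$
j\geq\max\{1,k-l\}.
$$

Let $w$ be one of these $l$ components. It is a sum of, say, $m$ of the $B$-components of $v$, and also a sum of $m_1$ of its $B_1$-components. By the maximality of $B$ we have $C_{B_1}(B)=B_0$. So $B_1$ permutes the eigenspaces of $B$ in orbits of length $r^j$. The span of the $B_1$-orbit of $w$ therefore has non-zero projection on at least $r^j$ of these eigenspaces. On the other hand, this span has a basis consisting of at most $m_1$ images of $w$, each with $m$ non-zero $B$-components. Thus $mm_1\geq r^j$, and $m+m_1\geq2\cdot2^{j/2}$. Summing over all $w$, we obtain
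$$
k\geq l\cdot2^{j/2}.
$$
Since $j\geq1$, this implies $1\leq l\leq k-1$, and it also implies $k\geq l\cdot2^{(k-l)/2}$. But the right-hand side is a log-concave function of $l$, and for $k\geq7$ it exceeds $k$ both at $l=1$ and at $l=k-1$. This contradiction proves \eqref{e-norm}.

We now treat both cases together. Put $b=\lfloor\log t\rfloor+1$, so that $r^b>t$. Let $|\Delta|\geq b+7$, and let $S$ be a Sylow $r$-subgroup of $G_{v_\Delta}$. By \eqref{e-norm} and the remark following \eqref{e-sum}, the group $S$ permutes the vectors $u_i$, $i\in\Delta$. By Lemma~\ref{l-set} there are a subset $\Gamma\subset\Delta$ of size $|\Delta|-b$ and a subgroup $S_0$ of index at most $t$ in $S$ that fixes $v_\Gamma$. The product $S_0C_B(v_\Gamma)$ is an $r$-subgroup of $G_{v_\Gamma}$. As $S_0\cap B\leq C_B(v_\Delta)$, its order is at least
$$
|S_0|\,r^b\geq|S|\,r^b/t>|S|.
$$
Therefore $|v_\Gamma^G|_r<|v_\Delta^G|_r$.

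If $t\geq sb+7$, we can take this step $s$ times and obtain $s+1$ different $r$-parts. Hence $t<sb+7$. But $t\geq5s^2$ would give $t\geq20$ and
$$
sb+7\leq\sqrt{t/5}\,(\log t+1)+7\leq t.
$$
Thus $t<5s^2$.
\end{proof}

A bound for the rank of an abelian $r$-group does not bound the derived length of its $r$-groups of automorphisms, since the exponent may be large. The next lemma takes care of this.

\begin{lemma}\label{l-exp}
If $A$ is an abelian normal $r$-subgroup and $R$ is an $r$-subgroup of $G$, then $\dl(R/C_R(A))<3\log s+6.4$.
\end{lemma}

\begin{proof}
Let $X$ be the dual group of $A$, written additively. Put $\Omega_i=\{\chi\in X\mid r^i\chi=0\}$, with $\Omega_i=0$ for $i\leq0$. If an automorphism $h$ of $X$ centralizes $\Omega_2$, then
\begin{equation}\label{e-low}
\Omega_i(h-1)\leq\Omega_{i-2}\qquad\text{for all }i.
\end{equation}
Put $R_1=C_R(\Omega_2)$. By Lemma~\ref{l-rank}(a) the rank of $A$ is less than $5s^2$, so $\Omega_2$ has composition length less than $10s^2$. Therefore $\dl(R/R_1)\leq\lceil\log(10s^2)\rceil$.

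Call $\chi\in X$ a \emph{weight} if $V_{\ker\chi}\ne0$. The weights are permuted by $G$, and they generate $X$ because $A$ acts faithfully. For $\chi,\chi'\in X$ of the same order, let $\delta(\chi,\chi')$ be the least $j\geq0$ such that $\langle r^j\chi\rangle=\langle r^j\chi'\rangle$. This number depends only on the kernels of $\chi$ and $\chi'$, and it is preserved by $G$. We claim that
\begin{equation}\label{e-dist}
\delta(\chi,\chi g)\leq s\qquad\text{for every weight $\chi$ and every }g\in R_1.
\end{equation}

Let $\chi$ have order $r^e$, and suppose that $j=\delta(\chi,\chi g)\geq2$. We first show that $\delta(\chi,\chi g^r)=j-1$. Since $g$ centralizes $\Omega_2$, we have $j\leq e-2$, and $r^j\chi g=\kappa r^j\chi$ for an integer $\kappa\equiv1\pmod{r^2}$. The automorphism $h=\kappa^{-1}g$ of $X$ centralizes $\Omega_2$ and acts on subgroups in the same way as $g$. The element $\psi=\chi h-\chi$ lies in $\Omega_j$, and $r^{j-1}\psi\notin\langle\chi\rangle$ by the minimality of $j$. By \eqref{e-low},
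$$
\chi h^r-\chi=\psi(1+h+\dots+h^{r-1})\equiv r\psi\pmod{\Omega_{j-2}}.
$$
So $h^r$ fixes $r^{j-1}\chi$ and moves $r^{j-2}\chi$ out of $\langle\chi\rangle$. This means that $\delta(\chi,\chi g^r)=j-1$.

By iteration we obtain weights $\chi_0=\chi,\chi_1,\dots,\chi_j$ of the same order with $\delta(\chi_0,\chi_i)=i$. Then $\delta(\chi_l,\chi_i)=i$ whenever $l<i$. Choose $0\ne u_i\in V_{\ker\chi_i}$ and put $v_i=u_0+\dots+u_i$.

Let $2\leq i\leq j$. Among $\chi_0,\dots,\chi_i$, only $\chi_i$ is at distance $i$ from all the others. Hence $G_{v_i}$, which permutes $u_0,\dots,u_i$, fixes $u_i$, and so $G_{v_i}\leq G_{v_{i-1}}$. Moreover, $\chi_i\notin\langle\chi_0,\dots,\chi_{i-1}\rangle$. Indeed, multiplication by $r^{i-1}$ maps this subgroup onto $\langle r^{i-1}\chi_0\rangle$, which does not contain $r^{i-1}\chi_i$. Thus $C_A(v_i)<C_A(v_{i-1})$. Since $C_A(v_{i-1})$ is a normal $r$-subgroup of $G_{v_{i-1}}$, the index $|G_{v_{i-1}}:G_{v_i}|$ is divisible by $r$. So the numbers $|v_1^G|_r,\dots,|v_j^G|_r$ are all different, and \eqref{e-dist} follows.

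By \eqref{e-dist}, the group $R_1$ normalizes the cyclic group $\langle r^s\chi\rangle$ for every weight $\chi$. Hence $R_1'$ centralizes $r^sX\cong X/\Omega_s$. In view of \eqref{e-low}, it acts trivially on the factors of the series $X\geq\Omega_s\geq\Omega_{s-2}\geq\dots\geq0$, which has length $1+\lceil s/2\rceil\leq s$. Since $C_R(X)=C_R(A)$, we conclude that
$$
\dl(R/C_R(A))\leq\lceil\log(10s^2)\rceil+1+\lceil\log s\rceil<3\log s+6.4.
\eqno\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-lin}]
Fix a prime $r\ne p$ and put $R=O_r(N)$. Let $C$ be a subgroup of $R$ given by Theorem~\ref{t-crit}. Put $A=Z(C)$ and $Z=\{a\in A\mid a^r=1\}$. All these subgroups are normal in $G$, and $C'\leq Z$ because $C/A$ is elementary abelian.

The group $C_R(A)$ acts trivially on both $C/A$ and $A$. Its derived subgroup therefore centralizes $C$ and lies in $A$. So $C_R(A)$ is metabelian, and $\dl(R)<3\log s+8.4$ by Lemma~\ref{l-exp}. This holds for all $r\ne p$, and $O_p(N)=1$. Hence
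\begin{equation}\label{e-fit}
\dl(F(N))<3\log s+8.4.
\end{equation}

Next we bound the rank of $C/A$. By Lemma~\ref{l-rank}(a), the rank of $Z$ is less than $5s^2$. We can therefore choose fewer than $5s^2$ homogeneous components of the $Z$-module $V$ on whose sum $Z$ acts faithfully. Let $W$ be one of them, and let $G_1$ be its stabilizer in $G$. Then $C\leq G_1$, and $|w^G|=|G:G_1|\,|w^{G_1}|$ for $0\ne w\in W$. So Lemma~\ref{l-rank} applies to the image of $G_1$ in $\GL(W)$.

Let $E$ be the image of $C$ in $\GL(W)$, and suppose that $E$ is not abelian. Then $E'$ is the image of $Z$ and has order $r$. Commutation defines a non-degenerate alternating form on $E/Z(E)$; let $2a$ be the dimension of this space. The inverse image of a maximal totally isotropic subspace is an abelian group of rank at least $a$. So $E$ has a maximal elementary abelian subgroup of rank at least $a$, and $a<5s^2$ by Lemma~\ref{l-rank}(b). Thus $E/Z(E)$ has rank less than $10s^2$, which is also true if $E$ is abelian.

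If $x\in C$ has central image in $E$ for each of the chosen components, then $[x,C]$ is a subgroup of $Z$ acting trivially on all of them, so $x\in A$. It follows that $C/A$ has rank less than $50s^4$.

Put $d=\lfloor2\log(100s^4)\rfloor$. By Theorem~\ref{t-mw}, the subgroup $N^{(d)}$ centralizes all composition factors of the $N$-modules $Z$ and $C/A$. Every $r'$-element of $N^{(d)}$ therefore centralizes $C/A$ and $Z$. By coprime action it centralizes $A$, then $C$, and then $R$. Since $r$ was arbitrary, Lemma~\ref{l-fit} gives $N^{(d)}\leq F(N)$. As $d<8\log s+13.3$, the theorem follows from \eqref{e-fit}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-main}]
The bound for $F(N)$ follows from Proposition~\ref{p-nil} applied to the subgroups $O_p(N)$.

Let $V=L/K$ be a chief factor of $G$ with $L\leq O_p(N)$. By Lemma~\ref{l-com}(c), for every prime $r\ne p$ the lengths of the $G$-orbits on $V$ have at most $s$ different $r$-parts. The image of $G$ in $\GL(V)$ is irreducible, so the image of $N$ has no non-trivial normal $p$-subgroup. By Theorem~\ref{t-lin}, the subgroup $D=N^{(d)}$, where $d=\lfloor11\log s+22\rfloor$, centralizes $V$.

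This holds for all such chief factors, so $D$ induces a $p$-group on $O_p(N)$ for every $p$. Lemma~\ref{l-fit} gives $D\leq F(N)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c-main}]
A group with one class size is abelian. For $s\geq2$, apply Theorem~\ref{t-main} with $N$ equal to the soluble radical.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c-char}]
We may assume that $N\ne1$. Since $\cd(G|F(N))\subseteq\cd(G|N)$, Theorem~\ref{t-ik} gives $\dl(F(N))\leq n$.

Let $V=L/K$ be a chief factor of $G$ with $L\leq O_p(N)$, and let $r\ne p$ be a prime. Take a non-trivial linear character $\lambda$ of $V$, its inertia group $T$ in $G/K$, and a Sylow $r$-subgroup $S$ of $T$. Then $\lambda$ extends to the semidirect product $VS$. The character of $T$ induced from this extension has degree prime to $r$, so it has an irreducible constituent $\psi$ of degree prime to $r$, and $\psi$ lies over $\lambda$. By Clifford's theorem, $\psi$ induces an irreducible character of $G/K$. Its degree belongs to $\cd(G|N)$ and has the same $r$-part as $|G/K:T|$.

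Thus the lengths of the non-zero orbits of $G$ on the dual module of $V$ have at most $n$ different $r$-parts. This module is irreducible and has the same kernel as $V$. We apply Theorem~\ref{t-lin} to it with $s=n+1$, and then use Lemma~\ref{l-fit} as in the proof of Theorem~\ref{t-main}. This gives $\dl(N/F(N))\leq11\log(n+1)+22$.
\end{proof}

\begin{remark}
The bound $2s-2$ is attained for $s=2$, but we do not know the true rate of growth in Corollary~\ref{c-main}. The group of unitriangular $m\times m$ matrices over $\mathbb F_p$ has derived length $\lceil\log m\rceil$ and at most $m^2$ class sizes, so the growth is at least logarithmic. By Theorem~\ref{t-main}, any faster growth must come from the Fitting subgroup. It would be interesting to decide whether the bound in Proposition~\ref{p-nil} can be made logarithmic, and whether the exact analogue $\dl(G)\leq s$ of Taketa's inequality holds for soluble groups with $s$ class sizes.
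\end{remark}

\begin{thebibliography}{99}

\bibitem{cam} A.~R.~Camina and R.~D.~Camina, The influence of conjugacy class sizes on the structure of finite groups: a survey, \emph{Asian-Eur. J. Math.} \textbf{4} (2011), 559--588.

\bibitem{ds} D.~L.~Donoho and P.~B.~Stark, Uncertainty principles and signal recovery, \emph{SIAM J. Appl. Math.} \textbf{49} (1989), 906--931.

\bibitem{gor} D.~Gorenstein, \emph{Finite groups}, 2nd ed., Chelsea, New York, 1980.

\bibitem{isa75} I.~M.~Isaacs, Character degrees and derived length of a solvable group, \emph{Canad. J. Math.} \textbf{27} (1975), 146--151.

\bibitem{isa08} I.~M.~Isaacs, Subgroups generated by small classes in finite groups, \emph{Proc. Amer. Math. Soc.} \textbf{136} (2008), 2299--2301.

\bibitem{ik} I.~M.~Isaacs and G.~Knutson, Irreducible character degrees and normal subgroups, \emph{J.~Algebra} \textbf{199} (1998), 302--326.

\bibitem{ish} K.~Ishikawa, On finite $p$-groups which have only two conjugacy lengths, \emph{Israel J. Math.} \textbf{129} (2002), 119--123.

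\bibitem{ito} N.~It\^o, On finite groups with given conjugate types. I, \emph{Nagoya Math. J.} \textbf{6} (1953), 17--28.

\bibitem{kel02} T.~M.~Keller, Orbit sizes and character degrees, III, \emph{J. Reine Angew. Math.} \textbf{545} (2002), 1--17.

\bibitem{kel06} T.~M.~Keller, Derived length and conjugacy class sizes, \emph{Adv. Math.} \textbf{199} (2006), 88--103.

\bibitem{khu} E.~I.~Khukhro, On a problem of B.~Hartley about a small centralizer in finite and locally finite groups, arXiv:2505.20999 (2025).

\bibitem{man} A.~Mann, Elements of minimal breadth in finite $p$-groups and Lie algebras, \emph{J. Aust. Math. Soc.} \textbf{81} (2006), 209--214.

\bibitem{mw} O.~Manz and T.~R.~Wolf, \emph{Representations of solvable groups}, London Math. Soc. Lecture Note Ser., vol.~185, Cambridge Univ. Press, 1993.

\bibitem{tak} K.~Taketa, \"Uber die Gruppen, deren Darstellungen sich s\"amtlich auf monomiale Gestalt transformieren lassen, \emph{Proc. Imp. Acad.} \textbf{6} (1930), 31--33.

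\bibitem{zg} W.~Zhou and I.~Gorshkov, On finite groups whose noncentral conjugacy class sizes are divisible by the smallest one, arXiv:2612.09694 (2026).

\end{thebibliography}

\end{document}
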